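\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calY}{\mathcal Y}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{N}
\newcommand{\smallmat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
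\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Subquadratic isogeny estimates and open image bounds\\ for elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G05; Secondary 11F80, 11G18, 11G50}

\begin{abstract}
Let $E$ be an elliptic curve without complex multiplication over a number field $K$, and let $h$ be its height. We prove that every $K$-rational cyclic isogeny of $E$ has degree $O_K(h^{3/2})$. This lowers the exponent $2$ in the isogeny estimates of Pellarin and of Gaudron and R\'emond. For $K=\QQ$ we show that a large non-surjective prime forces the conductor of a twist of $E$ to be small compared with $h$. Assuming GRH, we deduce that the non-surjective primes of $E$ are $O(h^{3/4})$ and that the adelic Galois image has index $O_\epsilon(h^{3/2+\epsilon})$; the previous exponents were $1$ and $2+\epsilon$. In place of transcendence theory we use Poisson summation to construct modular functions of small height that vanish only at CM points.
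\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $K$ be a number field and let $E/K$ be an elliptic curve that has no complex multiplication (CM) over $\Qbar$. Put $h(E):=\max\{1,h(j_E)\}$, where $h(j_E)$ is the absolute logarithmic Weil height of the $j$-invariant. Once a basis of $E[N]$ has been chosen, the action of $\Gal_K:=\Gal(\Qbar/K)$ on the $N$-torsion is described by a homomorphism
\[
\rho_{E,N}\colon \Gal_K\to\GL_2(\ZZ/N\ZZ).
\]
Serre proved that $\rho_{E,p}$ is surjective for all large primes $p$, and he asked whether ``large'' can be made to depend only on $K$ \cite{Ser72}. This question is open even for $K=\QQ$.

The known substitute is a bound in terms of $h(E)$, and it comes from transcendence theory. Masser and W\"ustholz \cite{MW90} showed that a $K$-rational cyclic isogeny of $E$ has degree $O_K(h(E)^4)$. Pellarin \cite{Pel01} obtained $O_K(h(E)^2)$, and Gaudron and R\'emond \cite{GR14} greatly improved the constant while keeping the exponent $2$. The same method shows that if the image of $\rho_{E,p}$ normalizes a Cartan subgroup, then $p=O_K(h(E))$; see \cite{LF16}. The last two bounds have a common shape: a non-CM point on a modular curve of degree $\mu$ over the $j$-line has height $\gg_K\mu^{1/2}$.

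In this article we raise the exponent $1/2$ to $2/3$. To state the dependence on $K$, define
\[
\vartheta_K(x):=\sum_{v}\log\Nm v,
\]
where $v$ runs over the primes of $K$ with residue degree $1$ and norm $\Nm v\le x$. The prime ideal theorem gives $\vartheta_K(x)\sim x$.

\begin{theorem}\label{T:main}
Let $E/K$ be a non-CM elliptic curve and let $N\ge2$ be an integer.
\begin{enumerate}
\item\label{T:main i} If $E$ has a $K$-rational cyclic subgroup of order $N$, then
\[
\vartheta_K(N^{2/3})\ll[K:\QQ]\,(h(E)+\log N),\qquad\text{and hence}\qquad N\ll_K h(E)^{3/2}.
\]
\item\label{T:main ii} If the image of $\rho_{E,N}$ lies in a Cartan subgroup, then
\[
\vartheta_K(N^{4/3})\ll[K:\QQ]\,(h(E)+\log N),\qquad\text{and hence}\qquad N\ll_K h(E)^{3/4}.
\]
\end{enumerate}
\end{theorem}

Theorem~\ref{T:main} is unconditional and its constants are effective. An isogeny of least degree between two non-CM curves over $K$ is cyclic and unique up to sign, so its kernel is $K$-rational. We thus have the following.

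\begin{corollary}\label{C:isogeny}
If $E$ and $E'$ are non-CM elliptic curves over $K$ that are isogenous over $\Qbar$, then there is an isogeny $E\to E'$ of degree $O_K(h(E)^{3/2})$.
\end{corollary}

\begin{example}
Take $K=\QQ(i)$. The CM curve $y^2=x^3+x$ has a $K$-rational $p$-isogeny for every prime $p\equiv1\pmod4$, so the non-CM hypothesis cannot be dropped. For the same reason, the isogeny character method of \cite{Maz78,LV14a} cannot by itself bound isogeny degrees over this field. Theorem~\ref{T:main} bounds them by an absolute constant times $h(E)^{3/2}$ for all non-CM curves $E/\QQ(i)$.
\end{example}

\subsection{Elliptic curves over $\QQ$}

Now let $E/\QQ$ be a non-CM elliptic curve. If $p>37$ is a prime for which $\rho_{E,p}$ is not surjective, then its image lies in the normalizer $C^+(p)$ of a non-split Cartan subgroup; this is the combined work of \cite{Ser81}, \cite{Maz78} and \cite{BPR13}. Theorem~\ref{T:main}(\ref{T:main ii}) then applies over a quadratic field, but that field varies with $E$. The next theorem controls its ramification. Let $\Sigma(E)$ be the set of primes $\ell\ge5$ at which every quadratic twist of $E$ has bad reduction.

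\begin{theorem}\label{T:conductor}
Let $E/\QQ$ be a non-CM elliptic curve. Let $N>1$ be an integer prime to $6$ for which the image of $\rho_{E,N}$ lies in $C^+(N)$.
\begin{enumerate}
\item\label{T:conductor i} We have
\[
\sum_{\ell\in\Sigma(E),\ \ell\nmid N}\log\ell\ \ll\ 2^{\omega(N)}N^{-1/3}\,(h(E)+\log N).
\]
\item\label{T:conductor ii} If $N=p$ is prime, then the sum of $\log\ell$ over the primes $\ell\le p^{4/3}$ at which $E$ has good ordinary reduction is $O(h(E)+\log p)$.
\end{enumerate}
\end{theorem}

Combining Theorem~\ref{T:conductor}(\ref{T:conductor i}) with the effective Chebotarev theorem gives new bounds in Serre's open image theorem. We write $\rho_E\colon\Gal_\QQ\to\GL_2(\hat\ZZ)$ for the inverse limit of the $\rho_{E,N}$.

\begin{theorem}\label{T:GRH}
Assume GRH for Dedekind zeta functions. Let $E/\QQ$ be a non-CM elliptic curve.
\begin{enumerate}
\item\label{T:GRH i} If $\rho_{E,p}$ is not surjective, then $p\ll h(E)^{3/4}$.
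\item\label{T:GRH ii} For every $\epsilon>0$ we have $[\GL_2(\hat\ZZ):\rho_E(\Gal_\QQ)]\ll_\epsilon h(E)^{3/2+\epsilon}$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not answer Serre's question: all of our bounds grow with $h(E)$. We are also unable to remove GRH from Theorem~\ref{T:GRH}; see \S\ref{S:limits}. No other result in this article is conditional.
\end{remark}

\subsection{Overview}

Suppose that the image of $\rho_{E,N}$ lies in a subring of $\Mat_2(\ZZ/N\ZZ)$ of large index. Then so does the Frobenius endomorphism of each reduction of $E$. Consequently, modulo every small prime, the point defined by $E$ on a suitable modular curve is congruent to a CM point of small discriminant. We construct a modular function of small degree and height that vanishes at all of these CM points, and we apply the product formula to its value at $E$. The function has \emph{no zeros other than CM points}, so this value is non-zero and no zero estimate is required.

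In \S\ref{S:modular} we collect what we need about modular curves and their CM divisors. In \S\ref{S:potential} we define an infinite sum $\calZ$ of CM divisors with positive Gaussian coefficients. We show that its divisor class is trivial and write down an explicit potential for it. Both steps rest on the sign $-1$ in a Poisson summation formula. In \S\ref{S:functions} we approximate $\calZ$ by divisors of modular functions and bound these functions at every place.

In \S\ref{S:inequality} we deduce our main inequality, Proposition~\ref{P:inequality}. We apply it to Frobenius endomorphisms in \S\ref{S:proof main}, which proves Theorem~\ref{T:main}. In \S\ref{S:proof Q} we apply it to the automorphisms that come from inertia and prove Theorems~\ref{T:conductor} and~\ref{T:GRH}. Finally, \S\ref{S:limits} explains where the exponents come from.

\subsection{Related results}

For $E/\QQ$, Le Fourn \cite{LF16} proved that the non-surjective primes are $O(h(E))$. Furio \cite{Fur24} bounded the adelic index by $h(E)^{3+o(1)}$, and Bisatt, Furio and Lombardo \cite{BFL26} improved this to $h(E)^{2+o(1)}$. These results are unconditional.

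Under GRH, the non-surjective primes are at most linear in the logarithm of the conductor, up to $\log\log$ factors. This is due to Serre \cite{Ser81} over $\QQ$, where the extra factors were removed by Mayle and Wang \cite{MaW24}, and to Larson and Vaintrob \cite{LV14b} over number fields. So for prime $N$, GRH gives more than Theorem~\ref{T:main}(\ref{T:main i}) does. However, the logarithm of the conductor can have the same order as $h(E)$, so these results do not give a bound that is sublinear in the height.

Our tools come from the theory of special cycles. The divisor relation that we use is a special value of the modularity theorem of Gross, Kohnen and Zagier \cite{GKZ87}, in the form proved by Borcherds \cite{Bor99}. The Green function in \S\ref{S:potential}, and the formula for its Laplacian, are due to Kudla \cite{Kud97}. The content of \S\S\ref{S:potential}--\ref{S:functions} can be viewed as a one-sided form, valid at any level, of the modularity of arithmetic generating series \cite{KRY06,ES18}. Elkies \cite{Elk91} bounded the number of supersingular primes by comparing congruences with CM points against the height, and Charles \cite{Cha18} used a similar comparison to produce exceptional isogenies.

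\subsection*{Notation and terminology}

Implied constants are absolute unless a dependence is indicated. We write $\omega(N)$ for the number of primes dividing $N$, and we put $\zeta_N:=e^{2\pi i/N}$ and $\log^+x:=\log\max\{1,x\}$. A point of the upper half plane $\HH$ is written $z=u+iy$, and $q:=e^{2\pi iz}$. Absolute values extend the usual ones on $\QQ$.

A \emph{Cartan subgroup} of $\GL_2(\ZZ/N\ZZ)$ is the unit group of an \'etale quadratic $\ZZ/N\ZZ$-algebra $A$, embedded in $\Mat_2(\ZZ/N\ZZ)$ by its action on itself in some basis. It is \emph{non-split} if $A/pA$ is a field for all primes $p\mid N$. When $N$ is a power of an odd prime and $A$ is non-split, we put $C^+(N):=A^\times\cup A^\times\iota$, where $\iota$ is the non-trivial automorphism of $A$. We have $\Mat_2(\ZZ/N\ZZ)=A\oplus A\iota$, and the elements of $A\iota$ have trace $0$. For any odd $N$, we let $C^+(N)$ be the product of the groups $C^+(p^k)$ over $p^k\,\|\,N$. Containment in these groups is always meant for a suitable basis of $E[N]$.

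\section{Modular curves and CM divisors}\label{S:modular}

\subsection{A quadratic space}\label{SS:space}

For a commutative ring $\mathcal O$, let $V(\mathcal O)$ be the quotient of $\Mat_2(\mathcal O)$ by the scalar matrices. Denote the class of $\smallmat{b}{-c}{a}{0}$ by $[a,b,c]$. The forms
\[
B(x,x'):=\tr(x)\tr(x')-2\tr(xx')=2ac'+2a'c-bb',\qquad D(x):=B(x,x)=4ac-b^2
\]
are invariant under conjugation, and $D(x)=4\det(x)-\tr(x)^2$. For an endomorphism $\alpha$ of an elliptic curve we likewise put $D(\alpha):=4\deg(\alpha)-\tr(\alpha)^2$.

For $x=[a,b,c]\in V(\RR)$ and $z\in\HH$, define
\[
R(x,z):=\frac{|az^2+bz+c|^2}{y^2},\qquad S(x,z):=\frac{a|z|^2+bu+c}{y},\qquad M:=S^2+R.
\]
A direct calculation gives $S^2=D+R$ and
\begin{equation}\label{E:majorant}
M(x,z)=2a^2y^2+(2au+b)^2+2(au^2+bu+c)^2/y^2.
\end{equation}
If $D(x)>0$, then $R(x,\cdot)$ vanishes at a single point $z_x\in\HH$. For all other $x\ne0$ it has no zero in $\HH$.

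For fixed $z$, let $r_1$ and $r_2$ be the real and imaginary parts of $(az^2+bz+c)/y$. Then $(S,r_1,r_2)$ are linear coordinates on $V(\RR)$ in which
\begin{equation}\label{E:coordinates}
D=S^2-r_1^2-r_2^2\qquad\text{and}\qquad M=S^2+r_1^2+r_2^2.
\end{equation}
Lebesgue measure in these coordinates is the self-dual measure for $B$. Taking $z=i$ shows that $V(\ZZ)$ has covolume $2$.

Let $E_z:=\CC/(\ZZ+\ZZ z)$. Using the basis $(1,z)$, we view a real matrix $x$ as an $\RR$-linear map $\tau\mapsto\nu_1\tau+\nu_2\bar\tau$ of $\CC$. One finds that $R(x,z)=4|\nu_2|^2$. In particular, $R$ does not depend on the choice of basis of the lattice, and
\[
\End(E_z)/\ZZ=\{x\in V(\ZZ):R(x,z)=0\}.
\]

\subsection{Modular curves}

Fix $N\ge3$. Let $\calY$ be the smooth affine curve over $\ZZ[1/N]$ that classifies pairs $(E,\beta)$, where $\beta\colon(\ZZ/N\ZZ)^2\to E[N]$ is an isomorphism. Let $Y$ be its generic fiber and let $X$ be the smooth compactification of $Y$. The curve $X$ is irreducible over $\QQ$, and its geometric components are indexed by the values of the Weil pairing. An element $g\in\GL_2(\ZZ/N\ZZ)$ acts by $\beta\mapsto\beta\circ g$.

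Let $\beta_z$ be the basis $(1/N,z/N)$ of $E_z[N]$, and put $P_g(z):=(E_z,\beta_z\circ g)$. The map $P_g$ identifies $\Gamma(N)\backslash\HH$ with a component of $Y(\CC)$ that depends only on $\det g$. As $y\to\infty$ the point $P_g(z)$ tends to a cusp $\infty_g$ with local parameter $q^{1/N}$, and every cusp has this form.

Let $f\ne0$ be a regular function on $Y$, defined over $\QQ$. The function $f_g:=f\circ P_g$ has an expansion in $\QQ(\zeta_N)((q^{1/N}))$ with bounded denominators; let $\lambda_f(g)$ be its leading coefficient. If $\sigma_d$ is the automorphism $\zeta_N\mapsto\zeta_N^d$ and $\delta_d:=\smallmat d001$, then evaluation on the Tate curve gives
\begin{equation}\label{E:Galois}
\sigma_d(f_g)=f_{\delta_dg}\qquad\text{and}\qquad\sigma_d(\infty_g)=\infty_{\delta_dg}.
\end{equation}

For a finite place $v$ of $\QQ(\zeta_N)$, let $\|f_g\|_v$ be the largest absolute value of a coefficient of $f_g$. This is the absolute value of $f$ along the irreducible component of the special fiber at $v$ that meets $\infty_g$. Suppose that $v\mid p$ and $p^k\,\|\,N$, with $k\ge0$. For a fixed value of the Weil pairing, the irreducible components of the special fiber are Igusa curves indexed by $\mathbb P^1(\ZZ/p^k\ZZ)$, and the component through a cusp is determined by the position of $\mu_{p^k}$ in the level structure; see \cite[Chs.~10, 12 and 13]{KM85}. Hence
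\begin{equation}\label{E:Igusa}
\|f_g\|_v=\|f_{g'}\|_v\qquad\text{whenever }\det g=\det g'\text{ and }g\equiv g'\!\!\pmod{p^k}.
\end{equation}

\subsection{Integrality}

The following lemma is all that we need at the primes dividing $N$.

\begin{lemma}\label{L:integral}
Let $H\subseteq\GL_2(\ZZ/N\ZZ)$ be a subgroup with surjective determinant that is the product of its images modulo the prime powers $p^k\,\|\,N$. Let $f\ne0$ be an $H$-invariant regular function on $Y$, defined over $\QQ$, whose zeros all have integral $j$-invariant. Then there are $c\in\QQ^\times$ and $m\ge1$ such that $F:=cf^m$ has the following properties.
\begin{enumerate}
\item\label{L:integral i} We have $|\lambda_F(g)|\le1$ for some $g$.
\item\label{L:integral ii} The function $F$ is integral over $\ZZ[j]$. If $r\ge0$ satisfies $\ord_qF_g\ge-r$ for all $g$, then $\log|F(P)|_w\le r\log^+|j(P)|_w$ for all $P\in Y(\Qbar)$ and all finite places $w$.
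\end{enumerate}
\end{lemma}

\begin{proof}
The product $\prod_gf_g$ is a polynomial in $j$ whose roots are algebraic integers, so its $q$-expansion is a rational multiple of a series with integer coefficients and leading coefficient $1$. The norm $\|\cdot\|_v$ is multiplicative and $|\lambda_f(g)|_v\le\|f_g\|_v$ for each $g$. It follows that $|\lambda_f(g)|_v=\|f_g\|_v$ for all $g$ and all finite $v$.

Let $v\mid p$ and $p^k\,\|\,N$, with $k\ge0$. If $g\equiv g'\pmod{p^k}$, then there is an $h\in H$ with $h\equiv I\pmod{p^k}$ and $\det(g'h)=\det g$. Since $f_{g'h}=f_{g'}$, we see from \eqref{E:Igusa} that $|\lambda_f(g)|_v$ depends only on $g$ modulo $p^k$. The $\sigma_d$ with $d\equiv1\pmod{p^k}$ permute the places above $p$ transitively. By \eqref{E:Galois}, we therefore have $|\lambda_f(g)|_v=p^{-e_p(g)}$ for a rational number $e_p(g)$ that is independent of $v\mid p$.

After replacing $f$ by a suitable $F=cf^m$, we have $\min_ge_p(g)=0$ for every prime $p$. By the Chinese remainder theorem, a single $g$ attains all of these minima. For this $g$ the number $\lambda_F(g)$ is a unit, so one of its conjugates $\lambda_F(\delta_dg)$ has absolute value at most $1$. This proves (\ref{L:integral i}).

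All the $F_g$ have integral coefficients. Hence $\prod_g(T-F_g)=T^n+\sum_{i\ge1}a_i(j)T^{n-i}$ with $a_i\in\ZZ[j]$ and $\deg a_i\le ri$, and (\ref{L:integral ii}) follows.
\end{proof}

\subsection{CM divisors}

For a subgroup $\fb\subseteq V(\ZZ/N\ZZ)$ and an integer $D\ge1$, let $Z(D,\fb)$ be the divisor on $Y$ in which the point $(E,\beta)$ has multiplicity
\[
\#\{x\in\End(E)/\ZZ:\ D(x)=D,\ \beta^{-1}x\beta\in\fb\}.
\]
It is defined over $\QQ$, it is invariant under the stabilizer of $\fb$, and for fixed $N$ its degree is $D^{O(1)}$. Its pullback under $P_g$ is the sum of the points $z_x$, where $x$ runs over the vectors with $D(x)=D$ in the lattice
\[
L_g(\fb):=\{x\in V(\ZZ):g^{-1}(x\bmod N)g\in\fb\}.
\]

We now recall the theorem of Gross--Kohnen--Zagier and Borcherds \cite[Theorem~4.5 and the correction]{Bor99}. Let $L\subseteq V(\ZZ)$ have finite index. With the quadratic form $D$, it is an even lattice of signature $(1,2)$; let $L'$ be its dual for the associated bilinear form $2B$. Let $\Gamma$ be a torsion-free congruence subgroup that preserves $L$ and acts trivially on $L'/L$. For $\gamma\in L'/L$ and $m>0$, the points $z_x$ with $x\in L+\gamma$ and $D(x)=m$ define a divisor $Z_{m,\gamma}$ on the affine curve $\Gamma\backslash\HH$. Given a linear form $\phi\colon\Pic(\Gamma\backslash\HH)\otimes\QQ\to\RR$, put
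\[
\Theta_\gamma(\tau):=\sum_{m>0}\phi(Z_{m,\gamma})e^{2\pi im\tau}.
\]
The theorem states that $(\Theta_\gamma)_\gamma$ is a holomorphic modular form of weight $3/2$ for the Weil representation of $L$. (There is no constant term because the Hodge bundle is torsion on the affine curve.) In particular, $\Theta_0(-1/\tau)=\zeta_8\,\tau^{3/2}\,|L'/L|^{-1/2}\sum_\gamma\Theta_\gamma(\tau)$. Taking $\tau=is$ with $s>0$ gives
\begin{equation}\label{E:GKZ}
\Theta_0(i/s)+s^{3/2}\,|L'/L|^{-1/2}\sum_{\gamma}\Theta_\gamma(is)=0.
\end{equation}
Note that every divisor occurs in \eqref{E:GKZ} with a positive coefficient.

\section{Construction of a potential}\label{S:potential}

Throughout \S\ref{S:potential} and \S\ref{S:functions}, we fix the following:
\begin{itemize}
\item an even integer $N\ge4$,
\item a subgroup $\fa\subseteq V(\ZZ/N\ZZ)$ that contains $\frac N2V(\ZZ/N\ZZ)$ and whose stabilizer $H$ in $\GL_2(\ZZ/N\ZZ)$ has surjective determinant.
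\end{itemize}
Let $\mu$ be the index of $\fa$ and put $t:=(2\mu)^{-2/3}$. Since $\fa$ is the product of its primary parts, $H$ satisfies the hypotheses of Lemma~\ref{L:integral}.

\subsection{The divisor $\calZ$}

Let $\fa^\perp\subseteq V(\ZZ/N\ZZ)$ be the orthogonal complement of $\fa$ for $B$; it is also stable under $H$. Define the formal sum
\begin{equation}\label{E:Z}
\calZ:=\sum_{D\ge1}e^{-\pi tD}Z(D,\fa)+\sum_{D\ge1}e^{-\pi D/(tN^2)}Z(D,\fa^\perp).
\end{equation}

Take any $g\in\GL_2(\ZZ/N\ZZ)$, and let $L^*$ be the dual of $L:=L_g(\fa)$ for $B$. Since $L\supseteq\frac N2V(\ZZ)$, we have $NL^*\subseteq V(\ZZ)$, and hence $NL^*=L_g(\fa^\perp)$. The lattice $L$ has covolume $2\mu$. So
\[
\Lambda_1:=t^{1/2}L_g(\fa)\qquad\text{and}\qquad\Lambda_2:=t^{-1/2}N^{-1}L_g(\fa^\perp)
\]
are dual lattices of covolume $1$, and
\begin{equation}\label{E:Z pullback}
P_g^*\calZ=\sum_{i=1,2}\ \sum_{x\in\Lambda_i,\ D(x)>0}e^{-\pi D(x)}\,[z_x].
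\end{equation}

\begin{lemma}\label{L:trivial class}
The series \eqref{E:Z} converges absolutely to $0$ in $\Pic(Y)\otimes\RR$.
\end{lemma}

\begin{proof}
This space is finite dimensional by the Mordell--Weil theorem. Modulo torsion, Picard groups of curves inject under extension of scalars and under pullback to finite covers. So it suffices to fix $g$, pull back to a curve $\Gamma\backslash\HH$ with $\Gamma\subseteq\Gamma(N)$ as in \S\ref{S:modular}, and apply a linear form $\phi$.

For $L=L_g(\fa)$ we have $L'=\frac12L^*$ and $|L'/L|=32\mu^2$. Take $s=2/t$, so that $s^{3/2}|L'/L|^{-1/2}=1$. In \eqref{E:GKZ}, a vector $x\in L$ then has coefficient $e^{-\pi tD(x)}$ in the first term, and a vector $x/2$ with $x\in L^*$ has coefficient $e^{-\pi D(x)/t}$ in the second. Thus the left side of \eqref{E:GKZ} is the value of $\phi$ on \eqref{E:Z pullback}.
\end{proof}

\subsection{Kudla's Green function}

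Let $\mathrm E_1(s):=\int_s^\infty e^{-r}\,dr/r$. For $x\in V(\RR)$, with $x\ne0$ in the first formula, define
\[
\xi(x,z):=e^{-\pi D(x)}\,\mathrm E_1(2\pi R(x,z)),\qquad\psi(x,z):=(4\pi S(x,z)^2-1)\,e^{-\pi M(x,z)}.
\]
Let $\Delta:=y^2(\partial_u^2+\partial_y^2)$. We use the hyperbolic area to identify functions with distributions, so that $\Delta\log|z-z_0|=2\pi[z_0]$, where $[z_0]$ is the unit mass at $z_0$.

\begin{lemma}\label{L:Kudla}
\begin{enumerate}
\item\label{L:Kudla i} We have $\Delta\xi(x,\cdot)=2\psi(x,\cdot)-4\pi e^{-\pi D(x)}[z_x]$, where the last term is omitted if $D(x)\le0$.
\item\label{L:Kudla ii} We have $\sum_{x\in\Lambda_1}\psi(x,z)+\sum_{x\in\Lambda_2}\psi(x,z)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
One checks that $\Delta S=2S$ and that the hyperbolic gradient satisfies $|\nabla S|^2=R$. Since $R=S^2-D$, this gives $\Delta R=4S^2+2R$ and $|\nabla R|^2=4S^2R$. Where $R\ne0$, the chain rule yields
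\[
\Delta\,\mathrm E_1(2\pi R)=e^{-2\pi R}\Big(\Big(\frac{2\pi}R+\frac1{R^2}\Big)4S^2R-\frac{4S^2+2R}{R}\Big)=2(4\pi S^2-1)e^{-2\pi R}.
\]
Near $z_x$, the function $\mathrm E_1(2\pi R)+2\log|z-z_x|$ is smooth. Part (\ref{L:Kudla i}) follows, since $M=D+2R$.

The function $(4\pi s^2-1)e^{-\pi s^2}$ is the negative of its Fourier transform. By \eqref{E:coordinates}, the same holds for $\psi(\cdot,z)$ with respect to $B$. Part (\ref{L:Kudla ii}) is therefore the Poisson summation formula.
\end{proof}

\subsection{The potential}

Let $\eta$ be the Dedekind eta function, and define
\[
\Xi_g(z):=\sum_{i=1,2}\ \sum_{x\in\Lambda_i,\ x\ne0}\xi(x,z),\qquad U_g(z):=-\tfrac12\,\Xi_g(z)-2\log\big(y|\eta(z)|^4\big).
\]
The function $y|\eta(z)|^4$ is $\SL_2(\ZZ)$-invariant. By the intrinsic description of $R$ in \S\ref{SS:space}, the value $U_g(z)$ depends only on the point $P_g(z)$. We thus obtain an $H$-invariant function $U\colon Y(\CC)\to[-\infty,\infty)$.

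\begin{proposition}\label{P:potential}
\begin{enumerate}
\item\label{P:potential i} We have $U\le\frac13\log^+|j|+O(1)$.
\item\label{P:potential ii} The function $U$ is locally integrable and satisfies $\Delta U=2\pi\calZ$.
\item\label{P:potential iii} There are real numbers $\varrho(g)$ and $\kappa(g)$ such that, as $y\to\infty$,
\[
\frac1N\int_0^NU_g(u+iy)\,du=\varrho(g)\log|q|+\kappa(g)+o(1).
\]
The corresponding mean of $|U_g|$ is $O_N(y)$.
\item\label{P:potential iv} We have $\varrho(g)\ge-\frac13$ and $\kappa(g)\ge-\log N-O(1)$. Moreover, $\varrho(\delta_dg)=\varrho(g)$ for all $d\in(\ZZ/N\ZZ)^\times$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\Xi_g\ge0$. On the standard fundamental domain, $-2\log(y|\eta|^4)\le2\pi y/3+O(1)$ and $2\pi y\le\log^+|j|+O(1)$. This proves (\ref{P:potential i}).

The standard inequality $\mathrm E_1(s)\le e^{-s}\log(1+1/s)$ gives
\begin{equation}\label{E:xi bound}
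0\le\xi(x,z)\le e^{-\pi M(x,z)}\log\big(1+1/(2\pi R(x,z))\big).
\end{equation}
The non-zero coordinates of vectors in $\Lambda_i$ are bounded away from $0$. Factoring $az^2+bz+c$, we see that the mean over $0\le u\le N$ of the logarithm in \eqref{E:xi bound} is $O_N(1+\log^+y)$, uniformly in $x$. So the series $\Xi_g$ converges locally in $L^1$, and $\Delta$ may be applied term by term. Since $\psi(0,z)=-1$, Lemma~\ref{L:Kudla} and \eqref{E:Z pullback} give $\Delta\Xi_g=4-4\pi P_g^*\calZ$. We also have $\Delta\log(y|\eta|^4)=-1$, and (\ref{P:potential ii}) follows.

We now compute the mean of $\Xi_g$. Let $b_i$ and $c_i$ be the positive generators of the groups
\[
\{b:[0,b,c]\in\Lambda_i\text{ for some }c\}\qquad\text{and}\qquad\{c:[0,0,c]\in\Lambda_i\}.
\]
We divide the non-zero vectors $[a,b,c]\in\Lambda_i$ into three classes.

First consider those with $a\ne0$. By \eqref{E:majorant} and \eqref{E:xi bound}, their total contribution tends to $0$ as $y\to\infty$.

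Next consider those with $a=0$ and a fixed $b\ne0$. Here $D=-b^2$ and $R=b^2+(bu+c)^2/y^2$, and $c$ runs over a coset of $c_i\ZZ$. We have $Nb\in c_i\ZZ$ because $\Gamma(N)$ preserves $\Lambda_i$. Unfolding the integral, we find that these vectors contribute $I(b)y/c_i$, where
\[
I(b):=e^{\pi b^2}\int_\RR\mathrm E_1\big(2\pi(b^2+s^2)\big)\,ds\ \ll\ b^{-2}e^{-\pi b^2}.
\]

Finally consider those with $a=b=0$. Put $\varepsilon:=\sqrt2\,c_i/y$ and $\theta(s):=\sum_{k\in\ZZ}e^{-\pi k^2s}$. Since $\theta(s)-s^{-1/2}$ decays rapidly as $s\to0$, these vectors contribute
\[
\sum_{k\ne0}\mathrm E_1(\pi\varepsilon^2k^2)=\int_{\varepsilon^2}^\infty(\theta(s)-1)\frac{ds}s=\frac2\varepsilon+2\log\varepsilon+C_0+o(1)
\]
for an absolute constant $C_0$.

The mean of $\Xi_g$ is therefore $Wy+2\log(2c_1c_2/y^2)+2C_0+o(1)$, where
\[
W:=\sum_{i=1,2}\frac1{c_i}\Big(\sqrt2+\sum_{k\ne0}I(kb_i)\Big)>0.
\]
The mean of $-2\log(y|\eta|^4)$ is $-2\log y+2\pi y/3$. The terms in $\log y$ cancel, and we obtain (\ref{P:potential iii}) with
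\[
\varrho(g)=\frac W{4\pi}-\frac13,\qquad\kappa(g)=-\log(2c_1c_2)-C_0;
\]
the bound for $|U_g|$ holds because $\Xi_g\ge0$.

Both $L_g(\fa)$ and $L_g(\fa^\perp)$ contain $NV(\ZZ)$. So $c_1\le t^{1/2}N$ and $c_2\le t^{-1/2}$, which gives the bound on $\kappa(g)$. Conjugation by $\delta_d$ multiplies the coordinates $a$ and $c$ on $V(\ZZ/N\ZZ)$ by units and fixes $b$. Replacing $g$ by $\delta_dg$ thus leaves $b_i$, $c_i$ and $W$ unchanged. This proves (\ref{P:potential iv}).
\end{proof}

\begin{example}
The definition of $U$ says that $\calZ$ behaves like the divisor of a holomorphic modular form of weight $4$ that vanishes to order $W/4\pi$ at the cusp. This gives a check on the normalizations. For $\mu=1$ we may work on $\SL_2(\ZZ)\backslash\HH$, where $\calZ$ has orbifold degree $0.009\ldots$ and $W/4\pi=0.324\ldots$. These add up to $4/12$, as the valence formula predicts.
\end{example}

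\section{Construction of modular functions}\label{S:functions}

The divisor $\calZ$ has infinite support and real coefficients, so it is not the divisor of a function. In this section we approximate it by divisors that are.

\begin{proposition}\label{P:functions}
There are non-zero regular functions $f_n$ on $Y$, defined over $\QQ$ and integral over $\ZZ[j]$, and integers $m_n\ge1$, such that the following hold.
\begin{enumerate}
\item\label{P:functions i} Every zero of $f_n$ on $Y$ is a CM point. For each $Q\in Y(\Qbar)$, the number $\liminf_n m_n^{-1}\ord_Qf_n$ is at least the multiplicity of $Q$ in $\calZ$.
\item\label{P:functions ii} There are $r_n\ge0$ with $\limsup_n r_n\le\frac13$ such that $m_n^{-1}\log|f_n(P)|_w\le r_n\log^+|j(P)|_w$ for all $P\in Y(\Qbar)$ and all finite places $w$.
\item\label{P:functions iii} For each $P\in Y(\CC)$ we have $\limsup_n m_n^{-1}\log|f_n(P)|\le\frac13\log^+|j(P)|+\log N+O(1)$.
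\end{enumerate}
\end{proposition}

We first express $U$ in terms of an ordinary Green function. Fix a component $X^\circ$ of $X(\CC)$ and a smooth probability measure $\nu$ on it. Let $G(P,Q)$ be a Green function on $X^\circ$: its Laplacian in $P$ is $2\pi(\nu-[Q])$, and $G(P,Q)+\log|T(P)-T(Q)|$ is smooth for any local coordinate $T$. Adding a constant, we may assume that $G\ge0$. We extend $G$ linearly to divisors in the second variable, discarding points that are not on $X^\circ$.

Let $\infty_g$ be a cusp of $X^\circ$, and consider the mean of $G(\cdot,Q)$ over the circle $|q^{1/N}|=r$. For $Q\ne\infty_g$, this mean is at most $G(\infty_g,Q)+O_G(1)$ and tends to $G^*(g,Q):=G(\infty_g,Q)$ as $r\to0$. For $Q=\infty_g$, it equals $-\log r+G^*(g,Q)+o(1)$ for some constant $G^*(g,Q)$.

Write $\calZ=\sum_ia_iZ_i$, where the $Z_i$ are the divisors in \eqref{E:Z} and $a_i>0$. If $x\in V(\ZZ)$ has $D(x)=D>0$, then $z_x$ has imaginary part at most $\sqrt D/2$. So $G^*(g,Q)\ll_G\sqrt D$ for all $Q$ in the support of $Z(D,\fb)$, and
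\begin{equation}\label{E:summable}
\sum_ia_i\big(\deg Z_i+G^*(g,Z_i)\big)<\infty.
\end{equation}
Let $\calC$ be the real cuspidal divisor in which $\infty_g$ has multiplicity $N\varrho(g)$. It is invariant under $H$. It is also invariant under $\Gal_\QQ$, by \eqref{E:Galois} and Proposition~\ref{P:potential}(\ref{P:potential iv}). Put $\calD:=\calZ+\calC$.

\begin{lemma}\label{L:Green}
The divisor $\calD$ has degree $0$ on $X^\circ$. There is a constant $k$ such that $U=k-G(\cdot,\calD)$ almost everywhere on $X^\circ$, and $\kappa(g)=k-G^*(g,\calD)$ for every cusp $\infty_g$ of $X^\circ$.
\end{lemma}

\begin{proof}
Let $e$ be the degree of $\calD$ on $X^\circ$ and put $\Phi:=U+G(\cdot,\calD)$. Away from the cusps, the Laplacian of $\Phi$ is the smooth measure $2\pi e\nu$. So near a cusp $\infty_g$, the function $\Phi$ agrees almost everywhere with the sum of a smooth function and a function that is harmonic on the punctured disc. The means of $|\Phi|$ over small circles are $O(\log(1/r))$, so this harmonic function has at worst a logarithmic singularity.

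By Proposition~\ref{P:potential}(\ref{P:potential iii}), \eqref{E:summable} and dominated convergence, the means of $\Phi$ tend to the finite limit $\kappa(g)+G^*(g,\calD)$. The singularity is therefore removable. Hence $\Phi$ is almost everywhere equal to a smooth function on the compact surface $X^\circ$ with Laplacian $2\pi e\nu$. This forces $e=0$ and makes $\Phi$ constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:functions}]
We claim that there are rational numbers $a_{i,n}$, zero for all but finitely many $i$ when $n$ is fixed, such that
\[
0\le a_{i,n}\le2a_i,\qquad\lim_na_{i,n}=a_i,\qquad\sum_ia_{i,n}Z_i=0\ \text{ in }\Pic(Y)\otimes\QQ.
\]
Indeed, finitely many of the classes of the $Z_i$ span all of them. By Lemma~\ref{L:trivial class}, the partial sums of $\sum_ia_iZ_i$ tend to $0$. They can thus be made equal to $0$ by changing the coefficients of these finitely many $Z_i$ by amounts that tend to $0$. The resulting positive real relations can be approximated by rational ones, which proves the claim.

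Choose rational cuspidal divisors $\calC_n\to\calC$, invariant under $H$ and $\Gal_\QQ$, such that $\calD_n:=\sum_ia_{i,n}Z_i+\calC_n$ has degree $0$. This is possible by Lemma~\ref{L:Green}. Since $H$ permutes the geometric components transitively, $\calD_n$ has degree $0$ on each of them.

Cuspidal divisors of degree $0$ on a component are torsion, by the theorem of Manin and Drinfeld \cite{Dri73}. So there are $m_n\ge1$ and $f_n\in\QQ(X)$ with $\operatorname{div}f_n=m_n\calD_n$. Replacing $f_n$ by the product of its translates, we may assume that it is $H$-invariant. Its zeros on $Y$ are CM points, and these have integral $j$-invariant. After a further replacement, we may therefore assume that $f_n$ satisfies the conclusions of Lemma~\ref{L:integral}. Each replacement multiplies $m_n$ by a positive integer.

Part (\ref{P:functions i}) is now clear. Part (\ref{P:functions ii}) follows from Lemma~\ref{L:integral}(\ref{L:integral ii}), since $m_n^{-1}\ord_q(f_n)_g\to\varrho(g)\ge-\frac13$.

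For (\ref{P:functions iii}), we may assume by $H$-invariance that $P\in X^\circ$. On $X^\circ$ we have $m_n^{-1}\log|f_n|=k_n-G(\cdot,\calD_n)$ for some constant $k_n$. Hence
\[
m_n^{-1}\log|\lambda_{f_n}(g)|=k_n-G^*(g,\calD_n)
\]
for each cusp $\infty_g$ of $X^\circ$. By Lemma~\ref{L:integral}(\ref{L:integral i}) and $H$-invariance, the left side is at most $0$ for one of these cusps. Dominated convergence and Lemma~\ref{L:Green} then give
\[
\limsup_nk_n\le\max_gG^*(g,\calD)=k-\min_g\kappa(g)\le k+\log N+O(1).
\]
By Fatou's lemma, $\liminf_nG(P,\calD_n)\ge G(P,\calD)$. Therefore
\[
\limsup_n m_n^{-1}\log|f_n(P)|\le k-G(P,\calD)+\log N+O(1).
\]
Away from the cusps, the function $k-G(\cdot,\calD)$ is subharmonic. It is at most $\frac13\log^+|j|+O(1)$ almost everywhere, by Lemma~\ref{L:Green} and Proposition~\ref{P:potential}(\ref{P:potential i}). The sub-mean value inequality shows that this bound holds at every point, and (\ref{P:functions iii}) follows.
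\end{proof}

\section{The height inequality}\label{S:inequality}

Fix the following:
\begin{itemize}
\item a non-CM elliptic curve $E/K$, an integer $N\ge2$ and a basis $\beta$ of $E[N]$,
\item a subgroup $\fa\subseteq V(\ZZ/N\ZZ)$ of index $\mu$ whose stabilizer contains $\rho_{E,N}(\Gal_K)$ and has surjective determinant.
\end{itemize}

Let $v\nmid6N$ be a prime of $K$, with residue characteristic $\ell$, at which $E$ has potentially good reduction. A place $w$ of $\Qbar$ above $v$ gives a reduction $\bar E_w/\bar\FF_\ell$ and a basis $\bar\beta$ of $\bar E_w[N]$. Define
\[
D_v:=\min\{D(\alpha):\ \alpha\in\End(\bar E_w),\ \ \bar\beta^{-1}\alpha\bar\beta\in\fa,\ \ \ell^2\nmid D(\alpha)\},
\]
with $D_v:=\infty$ if the set is empty. The last condition excludes $\alpha\in\ZZ$. The number $D_v$ does not depend on $w$, since $\fa$ is stable under $\rho_{E,N}(\Gal_K)$.

\begin{proposition}\label{P:inequality}
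With notation as above, we have
\[
\sum_{v:\ D_v\le4\mu^{2/3}}\frac{\log\Nm v}{\sqrt{D_v}}\ \ll\ [K:\QQ]\,\frac{h(E)+\log N}{\mu^{1/3}}.
\]
\end{proposition}

\begin{proof}
Replace $N$ by $2N$, the group $\fa$ by its inverse image, and $\beta$ by a lift. This changes neither $\mu$ nor the $D_v$, and it puts us in the setting of \S\ref{S:potential}. Let $f_n$ and $m_n$ be as in Proposition~\ref{P:functions}, and let $P:=(E,\beta)\in Y(\Qbar)$. Since $E$ does not have CM, we have $f_n(P)\ne0$.

Take $v$ with $D_v\le4\mu^{2/3}$, a place $w\mid v$, and an endomorphism $\alpha$ of $\bar E_w$ that attains the minimum $D_v$. By Deuring's lifting theorem \cite[Ch.~13, \S5]{Lan87}, the pair $(\bar E_w,\alpha)$ is the reduction at $w$ of a pair $(E',\alpha')$ over $\Qbar$. Lift $\bar\beta$ to a basis $\beta'$ of $E'[N]$, and put $Q:=(E',\beta')$. The points $P$ and $Q$ have the same reduction on $\calY$ at $w$.

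Each non-zero multiple of $\alpha'$ contributes to the first sum in \eqref{E:Z}. Since $tD_v<3$, the multiplicity of $Q$ in $\calZ$ is at least
\begin{equation}\label{E:multiplicity}
n_v:=\sum_{k\ne0}e^{-\pi tk^2D_v}\ \gg\ (tD_v)^{-1/2}\ \gg\ \mu^{1/3}/\sqrt{D_v}.
\end{equation}

We next bound the ramification of a field of definition. The order $\End(E')$ has conductor prime to $\ell$ because $\ell^2\nmid D_v$. So $\ell$ has ramification index at most $2$ in its ring class field, and hence in $\QQ(j_{E'})$. In residue characteristic $\ell\nmid6N$, the $N$-torsion field of a curve with potentially good reduction has ramification index at most $6$; see \cite[\S2]{ST68}. Thus $P$ and $Q$ are both defined over a finite extension of $K_v$ with ramification index at most $6\cdot2\cdot6=72$. Let $\mathcal O$ be its ring of integers and let $\varpi$ be a uniformizer.

The formal completion of $\calY_{\mathcal O}$ along the section $Q$ has coordinate ring $\mathcal O[[T]]$, with $T(Q)=0$ and $T(P)\in\varpi\mathcal O$. The function $f_n$ is regular on $\calY$, since it is integral over $\ZZ[j]$. It therefore lies in $T^{\ord_Qf_n}\mathcal O[[T]]$, and so $|f_n(P)|_w\le|\varpi|_w^{\ord_Qf_n}$. If $\varpi_v$ is a uniformizer of $K_v$, then Proposition~\ref{P:functions}(\ref{P:functions i}) gives
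\begin{equation}\label{E:local}
\limsup_nm_n^{-1}\log|f_n(P)|_w\le\frac{n_v}{72}\log|\varpi_v|_w.
\end{equation}

Now fix a finite set $\mathcal V$ of primes $v$ with $D_v\le4\mu^{2/3}$, and apply the product formula to $f_n(P)\in K(E[N])^\times$. We use \eqref{E:local} at the places above $\mathcal V$, Proposition~\ref{P:functions}(\ref{P:functions ii}) at the other finite places, and Proposition~\ref{P:functions}(\ref{P:functions iii}) at the infinite places. Dividing by $m_n$ and letting $n\to\infty$, we obtain
\[
\frac1{72\,[K:\QQ]}\sum_{v\in\mathcal V}n_v\log\Nm v\ \le\ \tfrac13h(j_E)+\log N+O(1).
\]
The proposition follows from \eqref{E:multiplicity}.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof main}

In case (\ref{T:main i}), choose a basis in which $\rho_{E,N}$ is upper triangular and let $A$ be the ring of upper triangular matrices. In case (\ref{T:main ii}), let $A$ be the algebra whose unit group is the given Cartan subgroup. Let $\fa$ be the image of $A$ in $V(\ZZ/N\ZZ)$. Its index is $\mu=N$ in the first case and $\mu=N^2$ in the second. Its stabilizer contains $A^\times$, which has surjective determinant and contains $\rho_{E,N}(\Gal_K)$. So Proposition~\ref{P:inequality} applies.

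Let $v\nmid6N$ be a prime of residue degree $1$ and norm $\ell\le\mu^{2/3}$ at which $j_E$ is integral. The curve $E$ acquires good reduction over the totally ramified extension $K_v(\varpi_v^{1/12})$, whose residue field is $\FF_\ell$. The Frobenius endomorphism $\alpha$ of this reduction acts on the $N$-torsion as an element of $\rho_{E,N}(\Gal_K)\subseteq A$. It satisfies $0<D(\alpha)\le4\ell<\ell^2$. Hence $D_v\le4\mu^{2/3}$.

By Proposition~\ref{P:inequality}, the sum of $\log\Nm v$ over these primes is $O([K:\QQ](h(E)+\log N))$. The primes dividing $6N$ contribute at most $[K:\QQ]\log(6N)$ to $\vartheta_K(\mu^{2/3})$, and the primes at which $j_E$ is not integral contribute at most $[K:\QQ]\,h(E)$. Therefore
\[
\vartheta_K(\mu^{2/3})\ll[K:\QQ]\,(h(E)+\log N).
\]
We have $\vartheta_K(x)\ge x/2$ once $x$ exceeds an effective constant depending on $K$. Since $N\le\mu$, we conclude that $\mu\ll_Kh(E)^{3/2}$. This proves both parts of the theorem.\qed

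\section{Proof of Theorems~\ref{T:conductor} and~\ref{T:GRH}}\label{S:proof Q}

\subsection{Proof of Theorem~\ref{T:conductor}}

For $p^k\,\|\,N$, write $C^+(p^k)=A_p^\times\cup A_p^\times\iota$. The images of $A_p$ and $A_p\iota$ in $V(\ZZ/p^k\ZZ)$ have index $p^{2k}$ and $p^k$, respectively, and both are stable under $C^+(p^k)$. Choosing one of the two for each $p$ gives $2^{\omega(N)}$ subgroups $\fa\subseteq V(\ZZ/N\ZZ)$. Each has index at least $N$ and satisfies the hypotheses of \S\ref{S:inequality}. Take a prime $\ell\in\Sigma(E)$ that does not divide $N$.

Suppose first that $e:=-\ord_\ell(j_E)$ is positive. By the theory of the Tate curve, the image of inertia at $\ell$ contains a conjugate of $\pm\smallmat1e01$. So $C^+(p^k)$ contains a conjugate $\gamma$ of $\smallmat1e01$. Since $\gamma$ has odd order, it lies in $A_p$. Every element of $A_p$ is a power of $p$ times a unit, so the image of $\gamma-1$ is $p^i(\ZZ/p^k\ZZ)^2$ for some $i$. This image is cyclic, and hence it is $0$. Thus $N\mid e$. The sum of $\log\ell$ over such primes is therefore at most $h(E)/N$.

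Now suppose that $j_E$ is integral at $\ell$. Inertia acts through a cyclic group of automorphisms of the reduction $\bar E_w$; see \cite[\S2]{ST68}. This group has order $3$, $4$ or $6$, since no quadratic twist of $E$ has good reduction. So $\bar E_w$ has an automorphism $\alpha$ with $D(\alpha)\in\{3,4\}$ that acts on the $N$-torsion as an element of $C^+(N)$. The class of this element lies in one of our subgroups $\fa$, and for that subgroup we have $D_\ell\le4$. Part (\ref{T:conductor i}) follows by applying Proposition~\ref{P:inequality} to each of the $2^{\omega(N)}$ subgroups.

For (\ref{T:conductor ii}) we may assume that $p>8$. Let $\fa$ be the image of $A_p$, so that $\mu=p^2$. If $\ell\le p^{4/3}$ is a prime of good ordinary reduction with $\ell\nmid6p$, then its trace of Frobenius satisfies $0<|a_\ell|\le2p^{2/3}<p$. So Frobenius has non-zero trace modulo $p$ and must lie in $A_p$. Hence $D_\ell\le4\ell\le4\mu^{2/3}$, and Proposition~\ref{P:inequality} gives the result.\qed

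\subsection{Proof of Theorem~\ref{T:GRH}}

For each prime $p>37$, let $k_p\ge0$ be the largest integer such that the image of $\rho_{E,p^{k_p}}$ lies in $C^+(p^{k_p})$. As recalled in \S\ref{S:intro}, we have $k_p=0$ exactly when $\rho_{E,p}$ is surjective. Put $N:=\prod_{p>37}p^{k_p}$; it is finite by the open image theorem \cite{Ser72}. The integer $N$ does not change under quadratic twists. So in bounding $N$ and its prime factors, we may assume that $E$ has good reduction outside $\Sigma(E)\cup\{2,3\}$.

Under GRH, Mayle and Wang \cite[Theorem~1]{MaW24} proved that every non-surjective prime is $O(1+\sum_\ell\log\ell)$, where $\ell$ runs over the primes of bad reduction. For $p\mid N$, Theorem~\ref{T:conductor}(\ref{T:conductor i}) at level $p$ now gives
\[
p\ll\log p+p^{-1/3}(h(E)+\log p).
\]
Hence $p\ll h(E)^{3/4}$, which proves (\ref{T:GRH i}).

\begin{lemma}\label{L:level}
Under GRH we have $N\ll_\epsilon h(E)^{3/4+\epsilon}$.
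\end{lemma}

\begin{proof}
We may assume that $N>1$. For $p\mid N$, let $\chi_p$ be the quadratic character of $\Gal_\QQ$ given by $C^+(p)/A_p^\times$. Complex conjugation has eigenvalues $1$ and $-1$, so every $\chi_p$ takes the value $-1$ on it.

Let $m$ be the least prime greater than $37$ that does not divide $N$. Then $m\ll\log N$ and $\rho_{E,m}$ is surjective. The common kernel of the $\chi_p$ contains all commutators, so its image under $\rho_{E,m}$ contains $\SL_2(\FF_m)$. Multiplying complex conjugation by an element of this kernel, we find a $\sigma\in\Gal_\QQ$ with $\tr\rho_{E,m}(\sigma)\ne0$ and $\chi_p(\sigma)=-1$ for all $p\mid N$.

Let $F$ be the field cut out by $\rho_{E,m}$ and the $\chi_p$. Its degree $n$ is at most $2^{\omega(N)}m^4\ll_\epsilon N^\epsilon$. It is unramified outside the set $\Sigma'$ consisting of $\Sigma(E)$ and the primes dividing $6mN$. Under GRH, \cite[Th\'eor\`eme~6]{Ser81} provides a prime $\ell\notin\Sigma'$ whose Frobenius in $\Gal(F/\QQ)$ is conjugate to $\sigma$ and which satisfies
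\[
\ell\ll n^2\Big(\log n+\sum_{\ell'\in\Sigma'}\log\ell'\Big)^2.
\]
The trace $a_\ell$ is non-zero modulo $m$. It is divisible by $N$, since Frobenius lies in $A_p\iota$ modulo each $p^{k_p}$. So $N\le|a_\ell|\le2\sqrt\ell$. By Theorem~\ref{T:conductor}(\ref{T:conductor i}) we obtain $N\ll_\epsilon N^\epsilon(1+N^{-1/3}h(E))$, and the lemma follows.
\end{proof}

It remains to compare $N$ with the adelic index of the original curve. Let $i_p$ be the index of its $p$-adic image in $\GL_2(\ZZ_p)$. We use the following known results.
\begin{itemize}
\item For each fixed $p$, the index $i_p$ is bounded independently of $E$ \cite{Ara08}.
\item If $p>37$ and $p\nmid N$, then $i_p=1$ \cite[Ch.~IV, \S3.4]{Ser68}.
\item If $p\mid N$, then the $p$-adic image is the full inverse image of $C^+(p^k)$ for some $k\ge1$ \cite{BFL26}. Hence $i_p\le p^{2k_p}$.
\item The adelic index is $O(6^s\prod_pi_p)$, where $s$ is the number of primes $p>5$ for which the image of $\rho_{E,p}$ lies in $C^+(p)$ \cite[\S1 and \S7]{Fur24}.
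\end{itemize}
Together these give $[\GL_2(\hat\ZZ):\rho_E(\Gal_\QQ)]\ll6^{\omega(N)}N^2$. Part (\ref{T:GRH ii}) now follows from Lemma~\ref{L:level}.\qed

\section{Where the exponents come from}\label{S:limits}

This section is informal, and none of our proofs rely on it.

The construction of \S\ref{S:potential} works for any $t>0$, provided that the terms coming from the dual lattice are multiplied by $t^{-3/2}/(2\mu)$. The resulting divisor gives substantial weight to CM points of discriminant up to about $1/t$, and it behaves like the divisor of a modular form of weight $2+t^{-3/2}/\mu$. The Frobenius congruences gain about $1/t$, while the product formula loses the weight times $h(E)$. The ratio of gain to weight is largest when $1/t$ has order $\mu^{2/3}$, which explains our choice of $t$.

When the image of $\rho_{E,p}$ is the full group $C^+(p)$, the Frobenius at $\ell$ lies in the Cartan subgroup only if $\chi_p(\ell)=1$. By Theorem~\ref{T:conductor}(\ref{T:conductor ii}), a curve for which $p/h(E)^{3/4}$ is large must be supersingular at almost all primes up to $p^{4/3}$. We cannot exclude this without GRH.

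A zero-free half plane $\operatorname{Re}s>\sigma_0$ for the relevant zeta functions would replace the linear bound of \cite{MaW24} by one with exponent about $1/(2-2\sigma_0)$. Combined with Theorem~\ref{T:conductor}(\ref{T:conductor i}), this improves on $p\ll h(E)$ only when $\sigma_0<2/3$. So even a general form of the half plane $\operatorname{Re}s>7/8$ recently announced in \cite{OAI26} would not suffice.

\end{document}
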